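\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\la}{\lambda}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\y}{\hat y}
\newcommand{\Gr}{\mathrm{Gr}}

\title{Cluster monomials in positive biperfect bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cluster monomials in $\Cx[N(w)]$ are known to be dual canonical, and McNamara has shown that they are dual $p$-canonical. We prove a result of this kind which does not refer to the construction of the basis. In every symmetrisable Kac--Moody type, a biperfect basis with nonnegative integer structure constants contains each cluster monomial up to a frozen factor. No factor is needed if the basis is stable under multiplication by the frozen variables. This proves the conjecture that cluster monomials lie in the Mirkovi\'c--Vilonen basis. It also applies to the simple modules of any KLR algebra over any field.
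\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be the maximal unipotent subgroup of a symmetrisable Kac--Moody group, whose Dynkin diagram we take to be connected. Each element $w$ of the Weyl group determines a finite dimensional subgroup $N(w)$. Its coordinate ring is both a subalgebra of $\Cx[N]$ and a cluster algebra \cite{BFZ,GLS,GY}. In finite type, the longest element gives the whole of $\Cx[N]$.

The algebra $\Cx[N]$ has several natural bases, which differ in general. They include the dual canonical basis, the dual semicanonical basis, the bases of simple modules over Khovanov--Lauda--Rouquier (KLR) algebras and, in finite type, the Mirkovi\'c--Vilonen (MV) basis coming from the geometric Satake correspondence. All of them are \emph{biperfect} in the sense of Baumann, Kamnitzer and Knutson \cite{BKK}. This notion is a classical version of McNamara's bases of dual canonical type \cite{McN}.

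One expects each of these bases to contain the cluster monomials. Gei\ss, Leclerc and Schr\"oer \cite{GLS} proved this for the dual semicanonical basis. For the dual canonical basis it is due to Kang, Kashiwara, Kim and Oh \cite{KKKO} in symmetric type (see also \cite{Qin17}), and to Qin \cite{Qin20} and McNamara \cite{McN} in general. McNamara also treats the dual $p$-canonical bases, which he obtains by folding symmetric KLR algebras in a characteristic prime to the order of the folding. For the MV basis it is a conjecture, made by Anderson and Kogan in type A \cite[Conjecture 5.1]{AK}; see also \cite[\S1.3]{BDK}. Baumann, Gaussent and Littelmann \cite[Proposition 7.2]{BGL} proved it for certain monomials in flag minors.

Generalised minors lie in every basis of dual canonical type \cite[Theorem 4.2]{McN}, but a biperfect basis need not contain all cluster monomials \cite[\S9]{Fei}. We show that positivity repairs this. Call a basis of an algebra \emph{positive} if its structure constants are nonnegative integers. Our main theorem is the following.

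\begin{theorem}\label{main}
Let $B$ be a positive biperfect basis of $\Cx[N]$ and let $\Delta_w$ be the product of the frozen variables of $\Cx[N(w)]$. Then $B_w=B\cap\Cx[N(w)]$ is a basis of $\Cx[N(w)]$ whose elements have nonnegative Laurent coefficients in every seed. Furthermore:
\begin{enumerate}
\item If $x$ is a cluster monomial, then $\Delta_w^mx\in B$ for all sufficiently large $m$.
\item If $\Delta_wB_w\subset B_w$, then $B_w$ contains every cluster monomial. In this case $B_w$ is pointed at every seed, and the degrees of its elements obey the tropical mutation rule.
\end{enumerate}
\end{theorem}

The hypothesis of (2) holds in the two main examples, and we deduce:

\begin{theorem}\label{mv}
In every finite type, all cluster monomials of $\Cx[N]$ lie in the Mirkovi\'c--Vilonen basis.
\end{theorem}

\begin{theorem}\label{klr}
Let $R$ be a KLR algebra of any symmetrisable type, over any field and with any choice of parameters. Up to a power of $q^{1/2}$, every quantum cluster monomial in $A_q(\n(w))$ is the class of a real simple $R$-module.
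\end{theorem}

For example, the MV basis for $SL_5$ is the set of cluster monomials, since these span $\Cx[N]$. In symmetric type, Theorem \ref{klr} contains the statement about cluster monomials in \cite[Theorem 1.1]{McN}. In other types it concerns the KLR algebras of the non-symmetric Cartan datum itself, with no restriction on the characteristic. The folded bases of \cite{McN} are not positive in general, and our theorem does not cover them. We have not been able to decide whether the hypothesis in Theorem \ref{main}(2) can be dropped.

Our induction on mutations is modelled on that of Qin \cite{Qin17,Qin19,Qin20}. His argument in \cite{Qin20} needs a quantum triangular basis which is permuted by the twist automorphism $\eta$, and we have neither property for the MV basis. Positivity replaces triangularity. The main new point is a replacement for invariance under $\eta$. After a stabilisation in the frozen directions, we prove that in finite type $\eta$ permutes the \emph{class} of positive biperfect bases. In infinite type we prove that $\eta^2$ preserves each such basis for a cofinal set of elements $w$.

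The recent preprint \cite{Pointed} gives criteria for the existence of positive compatibly pointed bases and applies them to quantum unipotent subgroups. We have seen only parts of it. It may well contain Theorem \ref{klr} and a criterion like Theorem \ref{criterion}, and we claim no priority for those two statements.

Sections \ref{s:minors}--\ref{s:twist} collect the known results that we use. Sections \ref{s:biperfect} and \ref{s:initial} study a positive biperfect basis at the initial seed, and Section \ref{s:mutation} carries out the induction on mutations. The twist is handled in Sections \ref{s:finite} and \ref{s:infinite}. We then examine the two examples and assemble the proofs.

\section{Generalised minors}\label{s:minors}

Let $\g$ be a complex symmetrisable Kac--Moody algebra with indecomposable Cartan matrix $a_{ij}=\langle h_i,\alpha_j\rangle$, Chevalley generators $E_i,F_i$ and Weyl group $W$. Let $\w_i$ be the fundamental weights, $P^+=\sum\N\w_i$ and $\rho=\sum\w_i$. Divided powers are written $X^{(n)}$. For a set $S$ of vectors, $\N S$ is the set of finite sums of elements of $S$.

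The algebra $A=\Cx[N]$ is the graded dual of $U(\n)$. It is graded by the positive root cone, and we refer to this grading as the weight. It has locally nilpotent derivations
\[
(\partial_if)(X)=f(XE_i),\qquad (\partial_i^*f)(X)=f(E_iX).
\]
For $f\ne0$, let $\e_i(f)$ be the largest $n$ with $\partial_i^nf\neq0$, and put $\partial_i^{\max}f=\partial_i^{(\e_i(f))}f$. By the Leibniz rule, $\e_i$ is additive on products and $\partial_i^{\max}$ is multiplicative. Define $\e_i^*$ and $\partial_i^{*\max}$ in the same way.

For $\la\in P^+$, let $V(\la)$ be the irreducible module with highest weight vector $v_\la$. Its Shapovalov form is normalised by $(v_\la,v_\la)=1$, and makes $E_i$ adjoint to $F_i$. The operator $\bar s_i=\exp(-E_i)\exp(F_i)\exp(-E_i)$ preserves the form. If $E_iv=0$ and $h_iv=mv$, then $\bar s_iv=F_i^{(m)}v$. Define $\bar w$ using a reduced word and set $v_{w\la}=\bar wv_\la$.

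For $v,v'\in V(\la)$, define $D(v,v')\in A$ by $D(v,v')(X)=(Xv,v')$. Then
\begin{equation}\label{derivs}
\partial_iD(v,v')=D(E_iv,v'),\qquad \partial_i^*D(v,v')=D(v,F_iv').
\end{equation}
The map $\Psi_\la(v)=D(v,v_\la)$ is injective, with image $\bigcap_i\ker(\partial_i^*)^{\langle h_i,\la\rangle+1}$. The generalised minor $D(w\la,u\la)=D(v_{w\la},v_{u\la})$ is multiplicative in $\la$, and is nonzero if $u\le w$ in the Bruhat order. Hence, if $s_iw<w$,
\begin{equation}\label{right}
\e_i(D(w\la,\la))=-\langle h_i,w\la\rangle,\qquad \partial_i^{\max}D(w\la,\la)=D(s_iw\la,\la),
\end{equation}
and if $u<s_iu\le w$,
\begin{equation}\label{left}
\e_i^*(D(w\la,u\la))=\langle h_i,u\la\rangle,\qquad \partial_i^{*\max}D(w\la,u\la)=D(w\la,s_iu\la).
\end{equation}

Put $\xi_i=D(s_i\w_i,\w_i)$. Since $\partial_i\xi_i=\partial_i^*\xi_i=1$, we have
\[
A=\Cx[\xi_i]\otimes\ker\partial_i=\Cx[\xi_i]\otimes\ker\partial_i^*.
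\]
Restriction identifies both kernels with the graded dual of $U(\n\cap s_i\n)$. Conjugation by $\bar s_i$ therefore gives an algebra isomorphism $T_i\colon\ker\partial_i\to\ker\partial_i^*$, the classical limit of Lusztig's symmetry. It satisfies
\begin{equation}\label{Ti}
T_iD(v,v')=D(\bar s_iv,\bar s_iv')\qquad\text{if }E_iv=E_iv'=0.
\end{equation}

\section{The cluster algebra}\label{s:cluster}

Fix a reduced word $w=s_{i_1}\cdots s_{i_l}$ and let $w_k=s_{i_1}\cdots s_{i_k}$. Put
\[
p_k=T_{i_1}\cdots T_{i_{k-1}}\xi_{i_k},\qquad x_k=D(w_k\w_{i_k},\w_{i_k}).
\]
We identify $A_w=\Cx[N(w)]$ with the subalgebra of $A$ killed by the infinitesimal right translations by $\n\cap w\n$. In particular $A\cap\operatorname{Frac}A_w=A_w$. It is the polynomial ring in $p_1,\dots,p_l$. If $w=s_iw'>w'$, then $A_{w'}\subset\ker\partial_i$ and $A_w=\Cx[\xi_i]\otimes T_iA_{w'}$.

Let $k^+$ be the least $m>k$ with $i_m=i_k$. We call $k$ exchangeable if $k^+$ exists, and frozen otherwise. For exchangeable $k$, put
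\begin{equation}\label{yhat}
\y_k=\frac{D(w_{k-1}\w_{i_k},\w_{i_k})}{D(w_{k^+}\w_{i_k},\w_{i_k})}\prod_{j\ne i_k}\left(\frac{D(w_{k^+}\w_j,\w_j)}{D(w_k\w_j,\w_j)}\right)^{-a_{ji_k}}.
\end{equation}
Each minor here is $1$ or one of the $x_m$. By \cite{GLS,GY}, $A_w$ is a cluster algebra. Its initial seed $t_0$ has cluster $x_1,\dots,x_l$, and the $k$-th column of the exchange matrix is the exponent vector of $\y_k$. This matrix has full rank.

For an integral weight $\mu$, set
\[
\Delta_{w,\mu}=\prod_jD(w\w_j,\w_j)^{\langle h_j,\mu\rangle}.
\]
These are the Laurent monomials in the frozen variables, and $\Delta_w=\Delta_{w,\rho}=D(w\rho,\rho)$. Let $L_w=A_w[\Delta_w^{-1}]$. A \emph{localised cluster monomial} is the product of a cluster monomial and some $\Delta_{w,\mu}$.

The variables of any seed are pairwise non-associate primes of $A_w$ \cite{GLSfact}. Together with the Laurent phenomenon, this gives:
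\begin{equation}\label{poles}
\parbox{0.8\textwidth}{An element of $L_w$ lies in $A_w$ if and only if its Laurent expansion at $t_0$ involves no negative power of a frozen variable.}
\end{equation}

Now let $t$ be any seed. When $t$ is fixed, we again write $x_k$ for its variables and $\y_k$ for the monomials given by the columns of its exchange matrix. For $g,g'\in\Z^l$, write $g'\preceq g$ if $x^{g'-g}$ is a product of nonnegative powers of the $\y_k$. This is the dominance order of \cite{Qin17}. An element of $L_w$ is \emph{pointed} at $t$ with degree $g$ if it equals $x^g$ plus a linear combination of $x^{g'}$ with $g'\prec g$. It is \emph{copointed} with codegree $g$ if the same holds with $g'\succ g$. A basis is (co)pointed at $t$ if its elements are (co)pointed at $t$ with pairwise distinct (co)degrees.

Let $t'$ be the mutation of $t$ at $k$. Then $x_kx_k'=M(1+\y_k)$ and $\y_k'=\y_k^{-1}$, where $M$ and $\y_k$ are Laurent monomials in the variables other than $x_k$. The element
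\[
\chi_g=x^g(1+\y_k)^{\max(-g_k,0)}
\]
is a Laurent polynomial in both seeds, pointed at $t$ with degree $g$. It is also pointed at $t'$, and we let $\phi(g)$ be its degree there. The bijection $\phi$ of $\Z^l$ is the usual tropical mutation. Every localised cluster monomial of $t$ or of $t'$ is of the form $\chi_g$.

\begin{theorem}[\cite{FZ4,GHKK}]\label{gvectors}
Each localised cluster monomial is pointed at every seed, and its degrees at adjacent seeds are related by $\phi$.
\end{theorem}

\begin{lemma}\label{line}
Let $f\in L_w$ and $g\in\Z^l$. Let $f_g$ be the sum of those terms of $f$ at $t$ whose monomials lie in $x^g\y_k^{\Z}$. Then $f_g\in\chi_g\Cx[\y_k^{\pm1}]$, and every term of $f_g$ at $t'$ is a term of $f$ at $t'$.
\end{lemma}

\begin{proof}
The distinct spaces $x^g\Cx(\y_k)$ are linearly independent, and the exchange relation shows that $t$ and $t'$ give the same collection of spaces. So $f_g$ is the part of the Laurent expansion of $f$ at $t'$ which lies in one of them. Substituting $x_k=M(1+\y_k)/x_k'$, we see that $x^gP(\y_k)$ can be a Laurent polynomial at $t'$ only if $(1+\y_k)^{\max(-g_k,0)}$ divides $P(\y_k)$.
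\end{proof}

\section{The twist automorphism}\label{s:twist}

Let $G$ be the simply connected Kac--Moody group generated by the real root subgroups. Write $N_\pm$ for the subgroups generated by the positive and negative ones, and $B_-$ for the negative Borel subgroup. Let $X_w=N_+\cap B_-w^{-1}B_-$ be the unipotent cell. Its ideal $I_w\subset A$ consists of the functions vanishing on all $E_{i_l}^{a_l}\cdots E_{i_1}^{a_1}$. Thus $\Psi_\la(v)\in I_w$ if and only if $v$ is orthogonal to the Demazure module
\[
V_w(\la)=\sum\Cx F_{i_1}^{a_1}\cdots F_{i_l}^{a_l}v_\la=U(\n)v_{w\la}.
\]
The twist was introduced in \cite{BZ}. We use the classical limit of its description by Kimura and Oya.

\begin{theorem}[{\cite[Theorems 4.13, 6.1 and 8.1]{KO}}]\label{ko}
Restriction to $X_w$ identifies $L_w$ with $\Cx[X_w]$. It therefore gives a homomorphism $r_w\colon A\to L_w$ with kernel $I_w$ which is the identity on $A_w$. There is an automorphism $\eta$ of $L_w$ such that
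\begin{equation}\label{eta}
\eta(r_w\Psi_\la(v))=\Delta_{w,-\la}\,D(v_{w\la},v)\qquad(v\in V(\la)).
\end{equation}
If $W$ is finite and $w=w_0$, then $\eta^6$ multiplies each weight vector by a Laurent monomial in the frozen variables.
\end{theorem}

Note that $\eta(\Delta_{w,\mu})=\Delta_{w,-\mu}$. Qin \cite[\S\S5 and 9.3]{Qin20} has shown that $\eta$ is a twist automorphism of Donaldson--Thomas type. We need this in the following form. The seed in (2) is one of those in \cite{GY}, and (3) incorporates the exchange of degrees and codegrees from \cite[\S3]{Qin19}.

\begin{theorem}\label{dt}
\begin{enumerate}
\item The automorphism $\eta$ permutes the localised cluster monomials.
\item There is a seed $t_0[1]$ with exchangeable variables $D(w\w_{i_k},w_k\w_{i_k})$, for $k$ exchangeable, whose $\y$-variables are the images of \eqref{yhat} under $\eta$.
\item For every seed $t$ there is an automorphism $\psi$ of $\Z^l$, with $\psi(g)_k=-g_k$ for all exchangeable $k$, such that $f\in L_w$ is copointed at $t$ with codegree $g$ if and only if $\eta(f)$ is pointed at $t$ with degree $\psi(g)$.
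\end{enumerate}
\end{theorem}

Fix a seed $t$ and $g\in\Z^l$. Let $c_k=\max(-g_k,0)$ for exchangeable $k$, and $c_k=0$ for frozen $k$. Following \cite{Qin17}, define
\begin{equation}\label{J}
J_g=x^{g-\psi(c)}\,\eta(x^c),\qquad J_g'=x^{g-\psi^{-1}(c)}\,\eta^{-1}(x^c).
\end{equation}
In each case the first factor has exponent $\max(g_k,0)$ at an exchangeable $k$, so it is a localised cluster monomial of $t$. By Theorem \ref{dt}(3), $J_g$ is pointed at $t$ with degree $g$, and $J_g'$ is copointed at $t$ with codegree $g$.

\section{Biperfect bases}\label{s:biperfect}

\begin{definition}
Let $B$ be a basis of $A$ which consists of weight vectors and contains $1$. It is right perfect if, for all $i$ and $n$, the operator $\partial_i^{(n)}$ maps $\{b\in B\mid\e_i(b)=n\}$ injectively into $B$. It is left perfect if the same holds for $\partial_i^*$ and $\e_i^*$. It is biperfect if it is both.
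\end{definition}

The biperfect bases of \cite{BKK} have these properties. If $B$ is right perfect, then $\e_i(f)$ is the maximum of $\e_i(b)$ over the elements $b$ occurring in $f$. So each $\ker\partial_i^n$ is spanned by a subset of $B$. The same applies on the left. Hence if $B$ is left perfect, then $B(\la)=\Psi_\la^{-1}(B)$ is a basis of $V(\la)$.

For the rest of this section $B$ is biperfect. The next two results are familiar for particular bases; compare \cite{Bau} and \cite[Remark 2.10]{BKK}.

\begin{lemma}\label{reflect}
If $v\in B(\la)$ and $E_iv=0$, then $\bar s_iv\in B(\la)$.
\end{lemma}

\begin{proof}
Let $h_iv=mv$ and expand $\bar s_iv=F_i^{(m)}v=\sum c_{v'}v'$ in $B(\la)$. Each $v'$ that occurs is killed by $E_i^{m+1}$, because $\bar s_iv$ is. It is not killed by $E_i^m$, because its $h_i$-weight is $-m$. So in $v=\sum c_{v'}E_i^{(m)}v'$ the vectors $E_i^{(m)}v'$ are distinct elements of $B(\la)$. There is therefore just one term, and its coefficient is $1$.
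\end{proof}

\begin{proposition}\label{initial}
We have $T_i(B\cap\ker\partial_i)=B\cap\ker\partial_i^*$. For every reduced word, $B$ contains the cluster monomials of $t_0$, the elements $p_k$, and the minors $D(w\w_{i_k},w_k\w_{i_k})$.
\end{proposition}

\begin{proof}
Write $b\in B\cap\ker\partial_i$ as $\Psi_\la(v)$. Then $E_iv=0$. Put $n=\langle h_i,\la\rangle$. By \eqref{Ti} and \eqref{derivs},
\[
T_ib=(\partial_i^*)^{(n)}\Psi_\la(\bar s_iv).
\]
This is nonzero, and $\e_i^*\le n$ on the image of $\Psi_\la$. So $T_ib\in B$ by Lemma \ref{reflect}. As $T_i$ is bijective, the first claim follows.

Write a cluster monomial of $t_0$ as $x=\prod_kD(w_k\la_k,\la_k)$, and let $\la=\sum\la_k$. Let $\operatorname{pr}\colon\bigotimes V(\la_k)\to V(\la)$ be the $\g$-module map sending $\bigotimes v_{\la_k}$ to $v_\la$. It satisfies $\Psi_\la\operatorname{pr}(\bigotimes v_k)=\prod\Psi_{\la_k}(v_k)$. Put $v=\operatorname{pr}(\bigotimes v_{s_{i_1}w_k\la_k})$. Then $\Psi_\la(v)$ is an initial cluster monomial for $s_{i_1}w$, so $v\in B(\la)$ by induction on $l$. Since $E_{i_1}v=0$ and $x=\Psi_\la(\bar s_{i_1}v)$, Lemma \ref{reflect} gives $x\in B$.

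By \eqref{Ti}, the remaining elements are obtained from initial cluster monomials for other words by applying the maps $T_i$.
\end{proof}

\section{The initial seed}\label{s:initial}

From now on $B$ is a positive biperfect basis and $B_w=B\cap A_w$. In this section all Laurent expansions are taken at $t_0$.

\begin{lemma}\label{Bw}
The set $B_w$ is a basis of $A_w$, and its elements have Laurent coefficients in $\N$. If $H$ is a frozen variable, then $HA_w$ is spanned by a subset of $B_w$.
\end{lemma}

\begin{proof}
Let $P$ be a monomial in the $p_k$. Then $P\in\N B$. Choose $a\in\N^l$ such that $x^aP$ is a polynomial in the $x_k$. By Proposition \ref{initial}, this polynomial is the expansion of $x^aP$ in $B$. If $b$ occurs in $P$, positivity shows that $x^ab$ is a sum of monomials occurring in $x^aP$. So $b$ has Laurent coefficients in $\N$, and lies in $A\cap\operatorname{Frac}A_w=A_w$. These elements $b$ span $A_w$, which proves the first claim.

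If $b\in B_w$ and $b'$ occurs in $Hb$, then every Laurent monomial of $b'$ occurs in $Hb$. So $b'/H\in A_w$ by \eqref{poles}.
\end{proof}

\begin{definition}
The stabilisation of $B_w$ is
\[
\BB_w=\{f\in L_w\mid \Delta_w^mf\in B\text{ for all sufficiently large }m\}.
\]
We also put $K_w=\bigcup_{m\geq0}\Delta_w^{-m}\N B_w$.
\end{definition}

\begin{lemma}\label{stable}
The set $\BB_w$ is a positive basis of $L_w$, and $\N\BB_w=K_w$. It contains the localised cluster monomials of $t_0$ and is stable under multiplication by every $\Delta_{w,\mu}$. The set $\BB_w\cap A_w$ is a basis of $A_w$.
\end{lemma}

\begin{proof}
Clearly $\BB_w$ is linearly independent, is contained in $K_w$, and is stable under multiplication by $\Delta_w^{\pm1}$. It contains the localised cluster monomials of $t_0$ by Proposition \ref{initial}.

Let $b\in B_w$ and consider the sum of the coefficients of $\Delta_w^mb$ in the basis $B$. This integer is weakly increasing in $m$. By Lemma \ref{Bw} it is at most the sum of the Laurent coefficients of $b$. So it is constant from some $m_0$ on, and then every basis element occurring in $\Delta_w^{m_0}b$ lies in $\BB_w$. Hence $K_w=\N\BB_w$. Since $K_w$ spans $L_w$ and is closed under products, $\BB_w$ is a positive basis.

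Multiplication by $\Delta_{w,\mu}$ is an automorphism of the additive monoid $K_w$. So it permutes the indecomposable elements, which form $\BB_w$. Finally, the elements of $\BB_w$ occurring in $b\in B_w$ involve only Laurent monomials of $b$, so they lie in $A_w$ by \eqref{poles}.
\end{proof}

The next lemma compares Lusztig data with string data. For their relation to degrees and codegrees in the dual canonical basis, see \cite{KK,FO}.

\begin{lemma}\label{orders}
There is a total order $<$ on the group of Laurent monomials, compatible with multiplication, such that $\y_k<1$ for all exchangeable $k$ and the following holds. The elements of $B_w$ have pairwise distinct largest monomials and pairwise distinct smallest monomials, and these occur with coefficient $1$. The same is true of $\BB_w$.
\end{lemma}

\begin{proof}
Let $f\in A$ be nonzero. Apply $T_i^{-1}\partial_i^{*\max}$ to $f$ for $i=i_1,\dots,i_l$ in turn, and let $\pi(f)\in\N^l$ record the values of $\e_i^*$ encountered. In the same way, apply the operators $\partial_i^{\max}$ and let $\kappa(f)$ record the values of $\e_i$. Order $\Z^l$ lexicographically. Then $\pi$ is additive on products. If $\pi(f)>\pi(f')$, then $f+f'$ and $f$ have the same value of $\pi$ and the same final output. The same statements hold for $\kappa$.

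By \eqref{right}, \eqref{left} and \eqref{Ti}, the first step of either procedure sends $x_k$ to $D(s_{i_1}w_k\w_{i_k},\w_{i_k})$. This is $1$ if $k=1$, and is an initial variable for $s_{i_1}w$ otherwise. So $\pi(x_k)$ and $\kappa(x_k)$ have $k$-th entry $1$ and later entries $0$, and the final output on $x_k$ is $1$. In particular $\pi$ and $\kappa$ extend to injective homomorphisms on the group of Laurent monomials.

Clearing denominators, we see that for $f\in A_w$ the value $\pi(f)$ is the maximum of $\pi$ on the monomials of $f$, and the final output is the coefficient of the maximising monomial. If $b\in B_w$, the final output lies in $B$, so it equals $1$. Each step is injective on $B$ once the recorded value is known, so $\pi(b)$ determines $b$. Again the same holds for $\kappa$.

Define $<$ using $\pi$. The $m$-th entry of $\pi(D(w_k\w_j,\w_j))$ is $1$ if $m\le k$ and $i_m=j$, and is $0$ otherwise. By \eqref{yhat}, the first nonzero entry of $\pi(\y_k)$ is a $-1$ in position $k$. So $\y_k<1$.

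It remains to show that $\pi$ and $\kappa$ order the monomials of a given weight in opposite ways. By \eqref{right} and \eqref{left},
\[
\pi(x_k)_1+\kappa(x_k)_1=\langle h_{i_1},\w_{i_k}-w_k\w_{i_k}\rangle,
\]
and $\w_{i_k}-w_k\w_{i_k}$ is the weight of $x_k$. So $\pi(M)_1=-\kappa(M)_1$ for a Laurent monomial $M$ of weight zero. If both entries vanish, the common image of $M$ under the first step again has weight zero. By induction, the first nonzero entries of $\pi(M)$ and $\kappa(M)$ are opposite, as required.

The claim for $\BB_w$ follows on multiplying by a power of $\Delta_w$.
\end{proof}

\begin{proposition}\label{pointed}
The basis $\BB_w$ is pointed at $t_0$. If $\eta^2(\BB_w)=\BB_w$, it is also copointed at $t_0$.
\end{proposition}

\begin{proof}
By \eqref{eta} and Proposition \ref{initial}, $\eta(x_k)\in K_w$. So $J_g\in K_w=\N\BB_w$ for all $g$. Let $b\in\BB_w$ have largest monomial $x^g$. This is also the largest monomial of $J_g$, so $b$ occurs in $J_g$ by Lemma \ref{orders}. All Laurent coefficients are nonnegative, so every monomial of $b$ occurs in $J_g$. Thus $b$ is pointed with degree $g$.

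If $\eta^2(\BB_w)=\BB_w$, then $\eta^{-1}(x_k)=\eta^{-2}\eta(x_k)\in K_w$. The same argument then applies to $J_g'$ and the smallest monomials.
\end{proof}

\section{Cluster mutation}\label{s:mutation}

In this section $t$ is any seed and $t'$ is its mutation at $k$. The two lemmas are versions of arguments of Qin \cite{Qin17,Qin19,Qin20}.

\begin{lemma}\label{contains}
A basis of $L_w$ which is pointed and copointed at $t$ contains the localised cluster monomials of $t$ and of $t'$.
\end{lemma}

\begin{proof}
Such a monomial is of the form $\chi_g$. Put $n=\max(-g_k,0)$ and expand $\chi_g$ in the basis. A maximal degree among the basis elements that occur cannot cancel, so it is an exponent of $\chi_g$. The same holds for a minimal codegree. Therefore, if $b$ occurs, all its monomials lie between $x^g\y_k^n$ and $x^g$ in the dominance order. This means that $b=x^gP(\y_k)$ for a polynomial $P$ of degree at most $n$. By Lemma \ref{line}, $b$ is a scalar multiple of $\chi_g$. The scalar is $1$ since $b$ is pointed.
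\end{proof}

If a positive basis of $L_w$ contains the localised cluster monomials of a seed, then its elements have nonnegative Laurent coefficients in that seed. As in \cite{HL}, one sees this by multiplying by a cluster monomial which clears denominators.

\begin{lemma}\label{step}
Let $\BB$ be a positive basis of $L_w$ which is pointed at $t$. Suppose it contains the localised cluster monomials of $t$, their images under $\eta$, and the localised cluster monomials of $t'$. Then $\BB$ is pointed at $t'$, and the degrees at $t$ and $t'$ are related by $\phi$.
\end{lemma}

\begin{proof}
Let $b\in\BB$ have degree $g$ at $t$. We have $J_g\in\N\BB$, and comparing maximal degrees at $t$ shows that $b$ occurs in $J_g$.

The two factors of $J_g$ in \eqref{J} have degrees $g-\psi(c)$ and $\psi(c)$. At least one of these has $k$-th entry zero, so $\chi_{g-\psi(c)}\chi_{\psi(c)}=\chi_g$. By Theorems \ref{gvectors} and \ref{dt}(1), $J_g$ is therefore pointed at $t'$ with degree
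\[
\phi(g-\psi(c))+\phi(\psi(c))=\phi(g).
\]
Since $\BB$ has nonnegative Laurent coefficients at $t'$, every exponent of $b$ at $t'$ is dominated by $\phi(g)$.

By Lemma \ref{line} and pointedness at $t$, we have $b_g=\chi_gQ(\y_k)$ for a polynomial $Q$ with constant term $1$. The same lemma shows that $(x')^{\phi(g)}(\y_k')^{-\deg Q}$ occurs in $b$. Hence $Q=1$, and $b$ is pointed at $t'$ with degree $\phi(g)$. These degrees are distinct because $\phi$ is a bijection.
\end{proof}

\begin{theorem}\label{criterion}
Let $\BB$ be a positive basis of $L_w$ such that $\eta^n(\BB)$ is pointed at $t_0$ for all $n\in\Z$. Then $\BB$ contains every cluster monomial.
\end{theorem}

\begin{proof}
This is clear if there is no exchangeable index. Otherwise, suppose that all the bases $\eta^n(\BB)$ are pointed at a seed $t$. By Theorem \ref{dt}(3), they are all copointed at $t$. By Lemma \ref{contains}, they all contain the localised cluster monomials of $t$ and $t'$. Applying this to $\eta^{n-1}(\BB)$ as well, we see that $\eta^n(\BB)$ satisfies the hypotheses of Lemma \ref{step}. So all the bases $\eta^n(\BB)$ are pointed at $t'$. The theorem follows by induction on the number of mutations.
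\end{proof}

\section{Finite type}\label{s:finite}

In this section $W$ is finite and $w=w_0$, so that $A_w=A$. We write $\Delta$ and $\BB$ for $\Delta_w$ and $\BB_w$. By \eqref{right} and \eqref{left}, $\e_i(\Delta)=\e_i^*(\Delta)=1$ for all $i$. Put
\[
d_i=\partial_i\Delta=D(s_iw_0\rho,\rho).
\]

\begin{lemma}\label{stablebip}
The set $\BB\cap A$ is a positive biperfect basis with stabilisation $\BB$.
\end{lemma}

\begin{proof}
By Lemma \ref{stable}, only biperfectness needs proof. Let $C$ be the set of $c\in\ker\partial_i$ such that $d_i^mc\in B$ for all large $m$. It is linearly independent. For $f\in\BB\cap A$ we have
\[
\partial_i^{\max}(\Delta^mf)=d_i^m\,\partial_i^{\max}f.
\]
So $\partial_i^{(n)}$ maps $\{f\in\BB\cap A\mid\e_i(f)=n\}$ injectively into $C$. It follows that $\ker\partial_i$ is spanned by $\BB\cap\ker\partial_i$. This set is contained in $C$, so it equals $C$. Hence $\BB\cap A$ is right perfect. The proof that it is left perfect is the same.
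\end{proof}

\begin{proposition}\label{class}
The set $B'=\eta(\BB)\cap A$ is a positive biperfect basis with stabilisation $\eta(\BB)$.
\end{proposition}

\begin{proof}
By Lemma \ref{stablebip} we may assume that $B=\BB\cap A$. Define $\Phi_\la\colon V(\la)\to A$ by
\[
\Phi_\la(v)=D(v_{w_0\la},v)=\Delta_{w_0,\la}\,\eta(\Psi_\la(v)).
\]
The presentation of $V(\la)$ as a lowest weight module shows that $\Phi_\la$ is injective, with image $\bigcap_i\ker\partial_i^{1-\langle h_i,w_0\la\rangle}$. The positive basis $\eta(\BB)$ is stable under multiplication by every $\Delta_{w_0,\mu}$. So $\Phi_\la(B(\la))\subset B'$. Consequently $B'$ is the directed union of the sets $\Phi_\la(B(\la))$, and is a positive basis of weight vectors containing $1$. Moreover $\Delta B'\subset B'$, the stabilisation of $B'$ is $\eta(\BB)$, and each $\ker\partial_i^n$ is spanned by a subset of $B'$.

We show that $B'$ is left perfect. We have $\partial_i^*\Phi_\la(v)=\Phi_\la(F_iv)$. For $v\in B(\la)$, let $a$ and $n$ be maximal with $E_i^av\ne0$ and $F_i^nv\ne0$. The representation theory of $\mathfrak{sl}_2$ gives $h_iv=(n-a)v$ and
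\[
F_i^{(n)}v=\bar s_iE_i^{(a)}v.
\]
This vector lies in $B(\la)$ by Lemma \ref{reflect}. Together with $n$ it determines $a$, and hence $v$. This proves the claim.

It follows that the image of $\Psi_\la$ is spanned by a subset of $B'$. So for any $u\in W$, some scalar multiple $\gamma D(u\la,\la)$ lies in $B'$. By \eqref{left}, a sequence of operators $\partial_j^{*\max}$ takes it to the constant $\gamma$, so $\gamma=1$. In particular $\xi_i$ and $d_i$ lie in $B'$.

Now fix $i$. Since the kernels of the powers of $\partial_i$ are spanned by subsets of $B'$, the operator $\partial_i^{(n)}$ maps $\{b\in B'\mid\e_i(b)=n\}$ bijectively onto a basis $C_n$ of $\ker\partial_i$. To prove that $B'$ is right perfect, we must show that $C_n=C_0$.

Positivity gives $C_mC_n\subset\N C_{m+n}$. As $1=\partial_i\xi_i\in C_1$, we obtain $C_n\subset\N C_{n+1}$. Conversely, let $c\in C_{n+1}$. As $d_i\in C_0$, we have $d_ic\in\N C_{n+1}$. On the other hand $d_ic$ lies in the span of $d_iC_n$, which is a subset of $C_{n+1}$ because $\Delta B'\subset B'$. Therefore $d_ic\in\N(d_iC_n)$, that is, $c\in\N C_n$. So $\N C_n=\N C_{n+1}$, and hence $C_n=C_{n+1}$.
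\end{proof}

\begin{corollary}\label{finite}
The basis $\BB_{w_0}$ contains every cluster monomial.
\end{corollary}

\begin{proof}
For $n\ge0$, Proposition \ref{class} shows that $\eta^n(\BB)$ is the stabilisation of a positive biperfect basis. So it is pointed at $t_0$ by Proposition \ref{pointed}. Theorem \ref{ko} and Lemma \ref{stable} give $\eta^6(\BB)=\BB$, so the same holds for all $n\in\Z$. Now apply Theorem \ref{criterion}.
\end{proof}

\section{Infinite type}\label{s:infinite}

We first move one letter from the end of a reduced word to its beginning. Shen and Weng \cite{SW} use similar moves to describe the Donaldson--Thomas transformations of double Bott--Samelson cells. Our concern is their effect on a basis.

\begin{lemma}\label{rotate}
Suppose that $u=s_iw's_i$ has length $\ell(w')+2$. Put $w=s_iw'$ and $\tilde w=w's_i$. There is an algebra isomorphism $\theta\colon L_{\tilde w}\to L_w$ such that $\theta(K_{\tilde w})=K_w$, and $\theta r_{\tilde w}=r_wT_i$ on $\ker\partial_i$.
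\end{lemma}

\begin{proof}
The algebra $A_u=\Cx[\xi_i]\otimes T_iA_{\tilde w}$ is also a polynomial ring in one variable over $A_w$. Consider its frozen variable $H=D(u\w_i,\w_i)$. Since $u\w_i$ is not a weight of $V_w(\w_i)$, we have $r_w(H)=0$. The kernel of $r_w$ on $A_u$ is a prime ideal meeting $A_w$ trivially, so it has height at most one. It therefore equals $HA_u$.

By \eqref{left}, $H=\xi_iH'+H''$, where $H''\in T_iA_{\tilde w}$ and
\[
H'=D(u\w_i,s_i\w_i)=T_iD(\tilde w\w_i,\w_i).
\]
So no nonzero multiple of $H$ lies in $T_iA_{\tilde w}$, and $\theta=r_wT_i$ is injective on $A_{\tilde w}$.

The vector $v_{\w_i}\wedge v_{s_i\w_i}\in\bigwedge^2V(\w_i)$ is a highest weight vector of weight $\w_i+s_i\w_i$. This gives the identity of \cite[Theorem 1.17]{FZ},
\[
D(w\w_i,\w_i)H'-D(w\w_i,s_i\w_i)H=\prod_{j\ne i}D(w\w_j,\w_j)^{-a_{ji}}.
\]
Also $T_iD(\tilde w\w_j,\w_j)=D(w\w_j,\w_j)$ for $j\ne i$. So $\theta$ extends to an injection $L_{\tilde w}\to L_w$ with $\theta(\Delta_{\tilde w,\mu})=\Delta_{w,s_i\mu}$. Its image contains $\Delta_w^{-1}$, the algebra $T_iA_{w'}$ and the element $\xi_i=-r_w(H'')/r_w(H')$. Hence $\theta$ is an isomorphism.

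By Lemma \ref{Bw}, the nonzero elements of $r_w(B_u)$ form a positive basis $\bar B$ of $r_w(A_u)$. It contains $B_w$, and it contains $\theta(B_{\tilde w})$ by Proposition \ref{initial}. For $b\in\bar B$ and large $m$, we thus have
\begin{align*}
\Delta_w^mb&\in\N\bar B\cap A_w=\N B_w,\\
\theta(\Delta_{\tilde w})^mb&\in\N\bar B\cap\theta(A_{\tilde w})=\N\theta(B_{\tilde w}).
\end{align*}
It follows that $K_w$ and $\theta(K_{\tilde w})$ both equal the semiring generated by $\bar B$ and the $\Delta_{w,\mu}$.

For the last claim, let $f\in\ker\partial_i$. For large $m$, the element $\Delta_{\tilde w}^mf$ lies in $A_{\tilde w}+(I_{\tilde w}\cap\ker\partial_i)$. So it suffices to prove that $T_i(I_{\tilde w}\cap\ker\partial_i)\subset I_w$. Suppose that $v\in V(\la)$ is killed by $E_i$ and orthogonal to $V_{\tilde w}(\la)$. Then it is orthogonal to $V_u(\la)=\sum_nF_i^nV_{\tilde w}(\la)$. This space is stable under $\bar s_i$, so $\bar s_iv$ is orthogonal to it too. If $w=s_{i_1}\cdots s_{i_l}$ is reduced, then
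\[
(T_i\Psi_\la(v))(E_{i_l}^{a_l}\cdots E_{i_1}^{a_1})=(\bar s_iv,\,F_{i_1}^{a_1}\cdots F_{i_l}^{a_l}\bar s_iv_\la).
\]
This vanishes because $s_{i_1}\cdots s_{i_l}s_i$ is a reduced word for $u$.
\end{proof}

\begin{proposition}\label{square}
If $\ell(w^2)=2\ell(w)$, then $\eta^2(\BB_w)=\BB_w$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{rotate} to the reduced words $s_{i_k}\cdots s_{i_l}s_{i_1}\cdots s_{i_k}$ for $1\le k\le l$, and compose. We obtain an automorphism $\Theta$ of $L_w$ which preserves $K_w$, hence $\BB_w$, and which equals $r_wT_{i_1}\cdots T_{i_l}$ on $A_w$. Writing $\w=\w_{i_k}$, we have by \eqref{Ti}
\[
\Theta(x_k)=r_wD(ww_k\w,w\w).
\]

We compare this with $\eta^2(x_k)$ at a point $n\in X_w$. The Bruhat decomposition gives $n\bar w=yhn'$, where $y\in N_-$, the element $h$ lies in the maximal torus, and $n'\in N_+\cap\bar w^{-1}N_-\bar w$. Then $nv_{w\la}=h^\la yv_\la$, so $\Delta_{w,\mu}(n)=h^\mu$. Let $y^T\in N_+$ be the adjoint of $y$ for the Shapovalov forms. By \eqref{eta}, the equation
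\[
\eta(r_wf)(n)=f(y^T)
\]
holds for $f=\Psi_\la(v)$, and so for all $f\in A$.

The word for $ww_k$ is reduced. So if $\beta$ is a positive root with $w\beta$ negative, then $w_k^{-1}\beta$ is positive. Therefore $n'$ fixes $v_{w_k\w}$, and
\[
yv_{w_k\w}=n\bar w(n')^{-1}h^{-1}v_{w_k\w}=h^{-w_k\w}\,nv_{ww_k\w}.
\]
Since $\eta(x_k)=\Delta_{w,-\w}D(w\w,w_k\w)$, we get
\[
\eta^2(x_k)(n)=h^\w\,(v_{w\w},yv_{w_k\w})=h^{\w-w_k\w}\,\Theta(x_k)(n).
\]
The weight of $x_k$ is $\w-w_k\w$. Taking Laurent expansions, we conclude that $\eta^2(f)=\Delta_{w,\nu}\Theta(f)$ for every $f\in L_w$ of weight $\nu$. By Lemma \ref{stable}, $\eta^2(\BB_w)\subset\BB_w$. Both sets are bases, so they are equal.
\end{proof}

\begin{corollary}\label{infinite}
If $\ell(w^2)=2\ell(w)$, then $\BB_w$ contains every cluster monomial.
\end{corollary}

\begin{proof}
By Propositions \ref{square} and \ref{pointed}, $\BB_w$ is pointed and copointed at $t_0$. By Theorem \ref{dt}(3), $\eta(\BB_w)$ is pointed at $t_0$. Each $\eta^n(\BB_w)$ is one of these two bases, so Theorem \ref{criterion} applies.
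\end{proof}

It remains to find enough such elements. Call a product in $W$ \emph{reduced} if the lengths of its factors add. If $xy$ is reduced, we call $x$ a prefix and $y$ a suffix of $xy$.

\begin{lemma}\label{cofinal}
If $W$ is infinite, every $w\in W$ is a suffix of an element $u$ with $\ell(u^2)=2\ell(u)$.
\end{lemma}

\begin{proof}
We first show that for any $x,y\in W$ there is a reduced product $xay$. Let $\operatorname{Inv}(x)$ be the set of positive roots made negative by $x^{-1}$. Consider the finite sets of real roots
\[
S=\bigcup_{y'\le y}y'\operatorname{Inv}(y^{-1}),\qquad S'=\bigcup_{x'\le x}-(x')^{-1}\operatorname{Inv}(x).
\]
The Dynkin diagram is connected, so the orbit of a real root spans the same space as the simple roots. As $W$ acts faithfully on this space, the orbit is infinite. A group is not a finite union of cosets of subgroups of infinite index \cite{Neu}. So there is $g\in W$ with $gS\cap S'=\emptyset$.

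Let $z$ be the Demazure product of $x$, $g$ and $y$. It has $x$ as a prefix and $y$ as a suffix, and $z=x'gy'$ for some $x'\le x$ and $y'\le y$. Thus
\[
\operatorname{Inv}(x)\subset\operatorname{Inv}(z)=\operatorname{Inv}(zy^{-1})\sqcup\bigl(-z\operatorname{Inv}(y^{-1})\bigr).
\]
By the choice of $g$, the set $\operatorname{Inv}(x)$ does not meet the second part. So $x$ is a prefix of $zy^{-1}$, which gives the required reduced product $z=xay$.

Now construct reduced products $q_n=q_{n-1}a_nw$, starting from $q_0=1$. By \cite{BH}, only finitely many sets occur among the cone types $\{v\in W\mid qv\text{ is reduced}\}$, for $q\in W$. Choose $m<n$ such that $q_m$ and $q_n$ have the same cone type, and put $u=q_m^{-1}q_n$. Then $w$ is a suffix of $u$. The product $q_mu$ is reduced, so $q_nu$ is reduced. Hence $q_muu$ is reduced.
\end{proof}

\section{MV cycles and KLR modules}

We now check the hypothesis of Theorem \ref{main}(2) in our two examples.

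Suppose first that $\g$ is finite dimensional. Let $G^\vee$ be the Langlands dual group of $G$, with maximal torus $T^\vee$, and let $\Gr=G^\vee((z))/G^\vee[[z]]$. The stable MV cycles are the irreducible components of the closures $\overline{S_+^0\cap S_-^{-\nu}}$ of intersections of opposite semi-infinite orbits. They index the MV basis $\{b_Z\}$, which is positive and biperfect by \cite[Theorem 1.3]{BKK}.

Let $\mathcal G\to\mathbb A^1$ be the Beilinson--Drinfeld Grassmannian whose fibre over $c$ classifies $G^\vee$-bundles on the line trivialised away from $0$ and $c$. This fibre is $\Gr\times\Gr$ if $c\ne0$, and $\Gr$ if $c=0$. By the product formula of \cite[\S7]{BKK}, $b_Z$ occurs in $b_{Z_1}b_{Z_2}$ only if $Z$ is an irreducible component of the zero fibre of the closure of $Z_1\times Z_2\times(\mathbb A^1\setminus0)$ in $\mathcal G$.

\begin{lemma}\label{mvstable}
The MV basis is stable under multiplication by $\Delta_{w_0}$.
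\end{lemma}

\begin{proof}
The Schubert variety $\overline{\Gr^\rho}$ is the MV cycle of lowest weight for $V(\rho)$. So for $Z_2=z^{-\rho}\overline{\Gr^\rho}$, the element $b_{Z_2}$ is a multiple of $\Psi_\rho(v_{w_0\rho})=\Delta_{w_0}$ \cite[\S6]{BKK}. By Proposition \ref{initial} they are equal.

Let $Z_1$ be any stable MV cycle. We claim that the zero fibre described above is irreducible. Multiplication by $(z-c)^\rho$ is an automorphism of $\mathcal G$ over $\mathbb A^1$. For $c\ne0$ it acts on the second factor by $z^\rho$, and on the first through $T^\vee[[z]]$. The latter group is connected and preserves the semi-infinite orbits, so it preserves $Z_1$. We may therefore replace $Z_2$ by $\overline{\Gr^\rho}$.

Let $Y$ classify triples $(c,\mathcal P_1,\mathcal P_2)$, where $\mathcal P_1\in Z_1$ is a modification of the trivial bundle at $0$, and $\mathcal P_2$ is a modification of $\mathcal P_1$ at $c$ of type at most $\rho$. This is an \'etale locally trivial bundle over $\mathbb A^1\times Z_1$ with fibre $\overline{\Gr^\rho}$. So $Y$ is proper over $\mathbb A^1$, and both $Y$ and its zero fibre are irreducible. Forgetting $\mathcal P_1$ maps $Y$ onto the closure of $Z_1\times\overline{\Gr^\rho}\times(\mathbb A^1\setminus0)$. This proves the claim.

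Hence $\Delta_{w_0}b_{Z_1}$ is a scalar multiple of a single basis element. The scalar is $1$ by Lemma \ref{orders}.
\end{proof}

Now let $\g$ be arbitrary, and let $R$ be a KLR algebra for $\g$ over any field, with any parameters as in \cite{KKOP21}. The Grothendieck ring of finite dimensional graded $R$-modules, under the convolution product $\circ$, is $A_q(\n)$. At $q=1$ the classes of the simple modules form a basis $B^R$ of $A$. It is positive because convolution is exact, and biperfect by the crystal theory of \cite{KL}. The modules in the subcategory $\mathcal C_w$ of \cite{KKOP18} span $A_q(\n(w))$, so the simple objects of $\mathcal C_w$ give $B^R_w$. A simple module $M$ is \emph{real} if $M\circ M$ is simple.

\begin{lemma}\label{klrstable}
The basis $B^R_w$ is stable under multiplication by $\Delta_w$.
\end{lemma}

\begin{proof}
The frozen variables are the classes of the determinantial modules $M(w\w_i,\w_i)$. These are real simple modules with affinisations, and they commute with all objects of $\mathcal C_w$ up to a grading shift \cite[Theorem 3.26 and \S5]{KKOP21}. The convolution of such a module with a simple module commuting with it is simple \cite{KP}.
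\end{proof}

\section{Conclusion}

Our last lemma passes from an element of $W$ to its suffixes.

\begin{lemma}\label{descend}
Let $w=s_{i_1}\cdots s_{i_l}$ be reduced and let $w'=s_{i_2}\cdots s_{i_l}$. If $\BB_w$ contains every cluster monomial, then so does $\BB_{w'}$.
\end{lemma}

\begin{proof}
Put $i=i_1$. By Theorem \ref{dt}(2) and \eqref{eta}, the seed $t_0[1]$ of $A_w$ has cluster $\{D(w\w_{i_k},w_{k-1}\w_{i_k})\}_{1\le k\le l}$, and its $\y$-variables are
\[
\frac{D(w\w_{i_k},w_{k-1}\w_{i_k})}{D(w\w_{i_k},w_{k^+}\w_{i_k})}\prod_{j\ne i_k}\left(\frac{D(w\w_j,w_{k^+}\w_j)}{D(w\w_j,w_k\w_j)}\right)^{-a_{ji_k}}.
\]
By \eqref{Ti}, $T_i$ carries the cluster and the $\y$-variables of the corresponding seed of $A_{w'}$ to those above with $k\ge2$. So $T_i$ commutes with all sequences of mutations of that seed, and it takes cluster monomials to cluster monomials.

If $x\in A_{w'}$ is a cluster monomial, we thus have $\Delta_w^mT_ix\in B$ for all large $m$. By \eqref{left} and Proposition \ref{initial},
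\[
\Delta_{w'}^mx=T_i^{-1}\partial_i^{*\max}(\Delta_w^mT_ix)\in B.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend the reduced word of $w$ on the left to a reduced word of $w_0$ if $W$ is finite, or of an element $u$ as in Lemma \ref{cofinal} if $W$ is infinite. Corollary \ref{finite} or \ref{infinite}, followed by repeated use of Lemma \ref{descend}, shows that $\BB_w$ contains every cluster monomial. This is (1).

By Lemma \ref{stable}, $\BB_w$ contains all localised cluster monomials. So its elements have nonnegative Laurent coefficients in every seed. The same then holds for the basis $B_w\subset\N\BB_w$ of Lemma \ref{Bw}. Proposition \ref{pointed}, Theorem \ref{dt}(1) and Lemma \ref{step} show that $\BB_w$ is pointed at every seed, with degrees related by tropical mutation.

If $\Delta_wB_w\subset B_w$, then $B_w\subset\BB_w$. Hence $B_w=\BB_w\cap A_w$, and (2) follows.
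\end{proof}

\begin{proof}[Proof of Theorem \ref{mv}]
Combine Theorem \ref{main}(2) with Lemma \ref{mvstable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{klr}]
By Theorem \ref{main}(2) and Lemma \ref{klrstable}, each cluster monomial is the class at $q=1$ of a simple object of $\mathcal C_w$. We lift this to the quantum cluster structure of \cite{GY} on $A_q(\n(w))$, with scalars extended to $\Z[q^{\pm1/2}]$.

Suppose that the quantum variables $X_j$ of a seed are, up to powers of $q^{1/2}$, the classes of simple modules $M_j$. This holds for the initial seed by \cite[\S4]{KKOP18}. Any convolution of the $M_j$ specialises to a cluster monomial, so it is simple. The same is true of its square, so it is real. This proves the theorem for the seed.

Let $X_kX_k'=Y_++Y_-$ be an exchange relation, where $Y_\pm$ are quantum cluster monomials multiplied by powers of $q^{1/2}$. Let $M'$ be a simple module specialising to $x_k'$. The exchange relation at $q=1$ determines the two composition factors of $M_k\circ M'$ up to shift. So $X_k[M']=q^aY_++q^bY_-$ for some $a,b\in\frac12\Z$, and
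\[
X_k\bigl([M']-q^aX_k'\bigr)=(q^b-q^a)Y_-.
\]
Suppose that the bracket on the left is nonzero. Divide by the largest power of $q^{1/2}-1$ which divides it, and put $q^{1/2}=1$. We find that $x_k$ divides a monomial in the other variables of the seed. This is impossible, as these variables are non-associate primes. So $[M']=q^aX_k'$, and the theorem follows by induction on the number of mutations.
\end{proof}

\end{document}
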